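\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, mathrsfs, enumerate}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Rr}{\mathscr{R}}
\newcommand{\Mg}{\overline{\mathcal{M}}_g}
\newcommand{\Mfive}{\overline{\mathcal{M}}_g[5]}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem*{Fthm}{Finiteness theorem}
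\newtheorem*{Tcor}{Thickness corollary}

\begin{document}

\title[Conformal blocks and rational points]{On Lee--Yang conformal blocks and rational points on moduli of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conformal blocks of the Lee--Yang vertex operator algebra give a projective local system on the proper stack obtained from the moduli stack of stable curves by extracting fifth roots along the boundary. We use it to prove the strong Bombieri--Lang conjecture for this stack in all sufficiently large genera. Factorization determines the Hodge--Tate weights. Together with rigidity, it also replaces the geometric origin normally required by the method of Lawrence and Venkatesh.
\end{abstract}

\maketitle

A rational, $C_2$-cofinite vertex operator algebra defines vector bundles of conformal blocks on $\Mg$. These decompose along the boundary by the factorization theorem of Damiolini, Gibney, and Tarasca \cite{DGT}. Their projectively flat connection has logarithmic poles, with local monodromy of finite order. The poles disappear once suitable roots are extracted along the boundary, leaving a local system on a \emph{proper} moduli space. In this paper we use one such local system to bound rational points.

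For large $g$, the coarse moduli space $\overline{M}_g$ is of general type \cite{HM, EH}. The Bombieri--Lang conjecture, in its strong form \cite{Lang}, therefore predicts that $\overline{M}_g$ and each of its finite covers contain a proper closed subset whose complement has finitely many points over every number field.

To state our results, let $\Mfive$ be the stack obtained from $\Mg$ by extracting a fifth root of the smoothing parameter of every node (\S\ref{sec:twisted}). It has finite \'etale covers which are smooth projective varieties of general type, such as certain moduli spaces of curves with non-abelian level structure (\S\ref{sec:examples}).

\begin{Fthm}[Theorem \ref{thm:main}]
There is an integer $g_0$ such that, for each $g\geq g_0$, there is a proper closed subset $\Sigma\subset \overline{M}_g$ with the following property. Let $K$ be a number field, and let $T$ be a projective variety over $K$ with a finite morphism to $\Mfive_K$. Then all but finitely many points of $T(K)$ map to $\Sigma$.
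\end{Fthm}

A node in a closed fiber of a stable model has \emph{thickness} $e$ if it is \'etale locally given by $xy=\pi^e$, with $\pi$ a uniformizer.

\begin{Tcor}
Let $g\geq g_0$, let $K$ be a number field, and let $S$ be a finite set of places. Consider the smooth curves of genus $g$ over $K$ which have stable reduction outside $S$, with all thicknesses divisible by $5$. Their moduli points are not Zariski dense in $M_g$. In fact, only finitely many of these points lie outside $\Sigma$.
\end{Tcor}

The number of places of bad reduction is not restricted here. Five is the smallest order of Dehn twists at which the $SO(3)$ or $SU(2)$ quantum representations have infinite image. The results have three limitations. We do not prove the conjecture for $\overline{M}_g$ itself, which is simply connected. We do not compute $g_0$. Finally, we describe $\Sigma$ only in terms of monodromy (\S\ref{sec:exceptional}).

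The local system we use is the Fibonacci representation. It is attached to the Virasoro vertex operator algebra of central charge $-22/5$, whose two simple modules have conformal weights $0$ and $-1/5$. Its rigidity allows one to assign a Galois representation to each rational point, and these fall into finitely many classes up to semisimplification (\S\ref{sec:galois}). Following Lawrence and Venkatesh \cite{LV}, we then show that a $p$-adic period map sends each class into a subvariety of large codimension in a flag variety. Propositions \ref{prop:weights} and \ref{prop:companion} make this possible.

In Proposition \ref{prop:weights}, we compute the Hodge--Tate weights from factorization. Their generating polynomial has only real roots, so their distribution is asymptotically Gaussian. This gives the codimension estimates of \S\ref{sec:flags}.

The estimates are useful only when the crystalline Frobenius has no eigenvalue of large multiplicity. In \cite{LV}, such a bound is read off from the $\ell$-adic cohomology of a smooth projective family. No family of this kind over $\Mfive$ is available to us. Instead we pass to an $\ell$-adic companion, which a priori is merely some rigid local system. In Proposition \ref{prop:companion}, we show that it has the same weights as the Fibonacci local system. The reason is that, at a maximally degenerate curve, factorization splits the fiber into lines on which the stabilizer acts by distinct characters.

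\subsection{History of the Diophantine problem}
Faltings proved the finiteness of curves with good reduction outside $S$ \cite{Fa83}, and the Bombieri--Lang conjecture for subvarieties of abelian varieties \cite{Fa94}. The first theorem, in its form for abelian varieties, also applies to many Shimura varieties \cite{Ullmo}. The second is not expected to apply here: Ivanov's conjecture predicts that, in large genus, the finite \'etale covers of $\Mfive$ have trivial Albanese variety. The thickness corollary is a higher-dimensional analogue of the theorem of Darmon and Granville on orbifold curves \cite{DG}.

Lawrence and Venkatesh proved non-density of integral points on moduli spaces of hypersurfaces \cite{LV}, and their method was developed further in \cite{LS}. The outline of \S\ref{sec:proof} is theirs, as are the use of Sen's theorem to find good Frobenius elements and the use of Hecke characters to control subrepresentations. Baldi, Klingler, and Ullmo showed how the Ax--Schanuel theorem can make the exceptional locus independent of the number field \cite{BKU}, and \S\ref{sec:exceptional} follows their idea. That companions of cohomologically rigid local systems are again rigid is due to Esnault and Groechenig \cite{EG18, EG20}.

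\subsection{History of the Hodge theory of conformal blocks}
Damiolini and Woike showed that the bundles of \cite{DGT} form a modular functor \cite{DW}. The role of root stacks for quantum representations was studied by Eyssidieux and Funar \cite{EF}, and by Deroin and March\'e \cite{DeM}. Godfard proved that the Fibonacci representations are rigid \cite{GoR}. He also constructed complex Hodge structures on modular functors and computed their Hodge numbers for $SU(2)$ \cite{GoH}; see \cite{BFM} for related results in genus zero. Proposition \ref{prop:weights} is a $p$-adic counterpart of that computation.

\section{Background}

Throughout, $g\geq 4$ and $\Qb\subset\CC$. We write $G_K$ for the absolute Galois group of a field $K$, and $\Fr$ for geometric Frobenius elements.

\subsection{Twisted curves}\label{sec:twisted}
Let $\Mfive$ be the stack of balanced twisted stable curves with stabilizer $\mu_5$ at each node \cite{Chiodo}. It is a smooth proper Deligne--Mumford stack over $\mathbb{Z}[1/5]$. The map $\Mfive\to\Mg$ is an isomorphism over $\mathcal{M}_g$, and \'etale locally it extracts a fifth root of each smoothing parameter.

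Over $\CC$, the fundamental group $\Gamma$ of $\Mfive$ is the quotient of the mapping class group by the fifth powers of all Dehn twists. The stack has a finite \'etale cover which is a smooth projective variety \cite{PJ, EF}. Its universal cover $\widetilde{X}$ is thus a complex manifold. As a space, $\widetilde{X}$ is the quotient of augmented Teichm\"uller space by the group generated by those fifth powers. In particular, each pants decomposition $P$ gives a point $\widetilde{x}_P\in\widetilde{X}$.

\subsection{The Fibonacci representation}\label{sec:fib}
Let $\overline{\rho}\colon\Gamma\to\PGL(H)$ be the $SO(3)$ quantum representation of level $5$ over $\Qb$ \cite{BHMV}, and set $N=\dim H$. We use only the four properties below. The first two express factorization. A \emph{labeling} of a pants decomposition $P$ is a function $c\colon P\to\{0,1\}$ such that no pair of pants has exactly one boundary component labeled $1$.

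\begin{enumerate}[(F1)]
\item For each $P$, one has $H=\bigoplus_c H_c$, a sum of lines indexed by labelings, compatibly with the action of mapping classes. Up to a common scalar, the twist along $\gamma\in P$ acts on $H_c$ by $\theta^{c(\gamma)}$. Here $\theta$ is a fixed primitive fifth root of unity.
\item Let $Q$ be obtained from $P$ by removing one curve, and let $S$ be the component of the complement of $Q$ which is not a pair of pants. For $b\colon Q\to\{0,1\}$, let $H_b$ be the sum of the $H_c$ with $c|_Q=b$. Then $\dim H_b\leq 1$, except in two cases where $\dim H_b=2$:
\begin{enumerate}[(i)]
\item $S$ is a one-holed torus with label $0$. Its mapping class group acts irreducibly on $H_b$, with finite projective image.
\item $S$ is a four-holed sphere with all labels $1$. Its pure mapping class group has Zariski dense image in $\PGL(H_b)$ \cite{FLW}.
\end{enumerate}
\item The image of $\overline{\rho}$ is Zariski dense in $\PGL(H)$ \cite{FLW, LW}.
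\item One has $H^1(\Gamma,\End H)=0$ \cite{GoR}.
\end{enumerate}
Property (F4) is proved in \cite{GoR} for the mapping class group, and it follows for $\Gamma$ by inflation.

\subsection{The varieties $X$ and $Y$}\label{sec:XY}
Let $\Pi$ be the group of pairs $(\gamma,A)\in\Gamma\times\SL(H)$ such that $A$ lifts $\overline{\rho}(\gamma)$. It is a central extension of $\Gamma$ by $\mu_N$, with a linear representation $\rho\colon\Pi\to\SL(H)$. By (F4), one has $H^1(\Pi,\End H)=0$.

Finitely generated linear groups are residually finite. Hence $\Pi$ has a normal subgroup $\Pi'$ of finite index which meets $\mu_N$ trivially and acts freely on $\widetilde{X}$. Set
\[
X:=\widetilde{X}/\Pi', \qquad G:=\Pi/\Pi'.
\]
Then $X$ is a smooth projective variety over $\Qb$, finite \'etale over $\Mfive$, and $X/G=\overline{M}_g$. Let $x_P\in X$ be the image of $\widetilde{x}_P$.

By the Godeaux--Serre construction \cite{Se58}, there is a simply connected smooth projective variety $Z$ over $\Qb$ with a free action of $G$. The smooth projective variety
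\[
Y:=(X\times Z)/G
\]
has fundamental group $\Pi$. Fix $z_0\in Z(\Qb)$, and map $X$ to $Y$ by $x\mapsto(x,z_0)$. Fix a pants decomposition $P_0$, and let $y_0\in Y$ be the image of $x_{P_0}$. Let $K_0\supset\QQ(\mu_5)$ be a number field over which these varieties, maps, and points, and the action of each element of $G$, are defined. As $Z$ is simply connected, local systems on $Y_K$ restrict to $G$-equivariant local systems on $X_K$, for $K\supset K_0$.

For a prime $\ell$, let $\Rr_\ell$ be the set of isomorphism classes of irreducible $\Qb_\ell$-local systems $r$ of rank $N$ on $Y_{\Qb}$ with $H^1(Y_{\Qb},\End r)=0$. For each prime $p$, fix an embedding of the coefficient field $\Qb$ of $\rho$ into $\Qb_p$. For almost all $p$, the image of $\rho$ is bounded, so $\rho$ defines an element $\rho_p\in\Rr_p$. We consider only such $p$.

\subsection{Hodge--Tate weights}\label{sec:HT}
An embedding $\sigma\colon\Qb\to\Qb_\ell$ determines a place of every number field. If a $\Qb_\ell$-representation $W$ of $G_K$ is de Rham at this place, let $D_\sigma(W)$ be the $\sigma$-component of its de Rham module. This is a filtered $\Qb_\ell$-vector space of the same dimension as $W$, and it does not change when $K$ is enlarged. The jumps of the filtration are the \emph{$\sigma$-weights} of $W$. We write $\overline{\sigma}$ for the complex conjugate of $\sigma$, with respect to a fixed isomorphism $\Qb_\ell\cong\CC$.

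\begin{enumerate}[(W1)]
\item On a smooth variety over a finite extension $L$ of $\QQ_\ell$, a geometrically irreducible $\Qb_\ell$-local system becomes de Rham after a twist by a character of $G_L$ \cite{Petrov}.
\item On a geometrically connected smooth variety, all stalks of a de Rham local system have the same $\sigma$-weights \cite{LZ}.
\item The Zariski closure of the image of a Hodge--Tate representation contains, after extension of scalars, a cocharacter whose weights are the $\sigma$-weights \cite{Sen}.
\item A character $\chi\colon G_K\to\Qb_\ell^\times$ which is de Rham above $\ell$ comes from an algebraic Hecke character \cite[Ch.~III]{Se68}. Thus, if $m_\tau$ is its $\tau$-weight, then $m_\tau+m_{\overline{\tau}}$ is independent of $\tau\colon K\to\Qb_\ell$. Moreover, if $v\nmid\ell$ is unramified for $\chi$, then some power $v^k$ has a generator $a$ with $\chi(\Fr_v)^k=\prod_\tau\tau(a)^{m_\tau}$.
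\end{enumerate}
By (W1) and (W2), a geometrically irreducible local system on $Y_K$ has $\sigma$-weights, defined up to a common shift.

\subsection{Crystalline local systems and companions}\label{sec:cris}
We use the following theorem on rigid local systems on smooth projective varieties.

\begin{theorem}[Esnault--Groechenig {\cite[\S\S 4--5]{EG20}}]\label{thm:EG}
For almost all $p$, the following holds for every $\sigma\colon\Qb\to\Qb_p$. Over a finite unramified extension $L$ of $\QQ_p$ containing $\sigma(K_0)$, the rigid local system $\rho_p$ extends to a crystalline local system $\LL^{\mathrm{cr}}$ on $Y_L$. The $\sigma$-component $\Ee_\sigma$ of the associated flat bundle is irreducible.
\end{theorem}

Let $k$ be the residue field of $L$, and set $f=[L:\QQ_p]$. Enlarging the finite set of excluded primes, we assume that all the data of \S\ref{sec:XY} have good reduction.

\begin{enumerate}[(C1)]
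\item The filtered flat bundle $\Ee_\sigma$ has rank $N$ and underlies a convergent $F$-isocrystal on $Y_k$. For $y\in Y(L)$, its fiber is $D_\sigma(\LL^{\mathrm{cr}}_y)$. The $f$-th power of the crystalline Frobenius acts on this fiber by a linear operator $\Phi_y$. Parallel transport converges on residue discs and commutes with the $\Phi_y$ \cite{Fa89}.
\item Let $T\to Y$ be a map from a smooth projective variety. The geometric \'etale cohomology groups of $T$ with coefficients in a tensor construction on $\LL^{\mathrm{cr}}$ have the same dimensions as the de Rham cohomology groups with coefficients in the same construction on $\Ee_\sigma$ \cite{Scholze}.
\item Fix $\ell\neq p$ and an isomorphism $\Qb_p\cong\Qb_\ell$. After multiplying its Frobenius by a constant, the irreducible $F$-isocrystal $\Ee_\sigma$ is pure and has a \emph{companion}. This is a $\Qb_\ell$-local system $\mathbb{M}$ on $Y_k$ with the same Frobenius eigenvalues at all closed points \cite{AE}. By purity and the equality of $L$-functions, $\End\mathbb{M}$ and $\End\Ee_\sigma$ have the same Betti numbers \cite[\S 7]{EG20}.
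\end{enumerate}

\subsection{The Ax--Schanuel theorem}\label{sec:AS}
Let $\Ee$ be a flat bundle of rank $N$ on $X_\CC$, with monodromy Zariski dense in $\PGL_N$ and with a filtration $F$ by algebraic subbundles. Call an irreducible closed subvariety of $X_\CC$ \emph{$\Ee$-small} if the monodromy on a resolution of it is not Zariski dense in $\PGL_N$. For the flat bundle given by $\rho$, we say simply \emph{small}. Subvarieties of $\Ee$-small subvarieties are $\Ee$-small, since a dominant map of smooth varieties has image of finite index on fundamental groups.

Fix a vector space $D$ of dimension $N$, and let $\Ff$ be the variety of filtrations of $D$ of the same type as $F$. Let $\mathcal{P}\to X_\CC$ be the $\PGL_N$-bundle of isomorphisms $u\colon\Ee_x\to D$, taken up to scalars. It is foliated by horizontal leaves, and it carries the map
\[
\varpi\colon\mathcal{P}\to\Ff,\qquad (x,u)\mapsto u(F_x).
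\]

\begin{theorem}[{\cite[Thm A]{BCFN}}]\label{thm:AS}
Let $\Zz\subset\Ff$ be closed of codimension greater than $\dim X$. Then each irreducible component of the intersection of $\varpi^{-1}(\Zz)$ with a leaf projects into an $\Ee$-small subvariety of $X_\CC$.
\end{theorem}

Indeed, the cited theorem applies to a component $U$ of the intersection of a leaf with a subvariety $V\subset\mathcal{P}$ whenever $\dim V<\dim U+\dim\PGL_N$. Here $\dim\varpi^{-1}(\Zz)<\dim\PGL_N$.

\section{Galois representations attached to rational points}\label{sec:galois}

\subsection{Descent and finiteness}
The following combines arguments of Simpson \cite{Simpson} and Faltings \cite{Fa83}.

\begin{lemma}\label{lem:descent}
The set $\Rr_\ell$ is finite. Each $r\in\Rr_\ell$ extends to a local system $\LL$ on $Y_K$, for some number field $K$, with the following property. For each finite extension $K'/K$, the stalks $\LL_y$ with $y\in Y(K')$ are unramified outside a common finite set of places, and have finitely many semisimplifications.
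\end{lemma}

By Schur's lemma, two extensions of $r$ over the same field differ by a character of the Galois group of that field.

\begin{proof}
Each $r\in\Rr_\ell$ gives an isolated point of the character variety of $\Pi$, so $\Rr_\ell$ is finite. The group $G_{K_0}$ permutes $\Rr_\ell$ with closed stabilizers. Hence $r$ is fixed by $G_K$ for some number field $K$.

Say $r$ is defined over the finite extension $E$ of $\QQ_\ell$. The point $y_0$ gives $\pi_1(Y_K)=\widehat{\Pi}\rtimes G_K$, and the intertwiners between $r$ and its conjugates define a continuous homomorphism $G_K\to\PGL_N(E)$. After enlarging $K$, this lifts to a homomorphism into a torsion-free open subgroup of $\SL_N(E)$. The lift defines $\LL$.

Let $w$ be a place of good reduction. The group $r(\widehat{\Pi})$ is virtually pro-$\ell$, so its order is prime to the residue characteristic for almost all $w$. For such $w$, Grothendieck's specialization theorem shows that $r$ factors through the fundamental group of the geometric special fiber.

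Let $J$ be the kernel of the map from $\pi_1(Y_{K_w^{\mathrm{ur}}})$ to that group. Then $[J,\widehat{\Pi}]\subset J\cap\widehat{\Pi}\subset\ker r$, so $J$ acts by scalars. Now $J$ is generated by $J\cap\widehat{\Pi}$ and the inertia group, embedded by $y_0$. A torsion-free subgroup of $\SL_N(E)$ contains no nontrivial scalar, so $J$ acts trivially. Thus $\LL$ extends to the smooth proper model of $Y$ at $w$.

It follows that, at places above $w$, the stalk $\LL_y$ is unramified and its Frobenius trace depends only on the reduction of $y$. This trace therefore takes finitely many values. By Faltings's lemma, semisimple representations into $\mathrm{GL}_N(E)$ which are unramified outside a given finite set are determined by their traces at finitely many other places.
\end{proof}

\section{Weights from factorization}\label{sec:weights}

Let $\LL$ be an extension of $\rho_p$ as in Lemma \ref{lem:descent}. For a pants decomposition $P$, the point $\widetilde{x}_P$ identifies the stalk of $\LL$ at $x_P$ with $H\otimes\Qb_p$. Let $I_P\subset\Pi$ be the finite abelian group generated by the lifts of the twists along $P$. It fixes $\widetilde{x}_P$, so it embeds in $G$. By (F1), it acts on the lines $H_c$ by distinct characters $\psi_c$. This action commutes with the Galois action on the stalk. Hence the Galois group of a field of definition of $x_P$ acts on each $H_c$ by a character $\chi_c$.

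\subsection{The four-holed sphere}
We begin with the local system in case (ii) of (F2).

\begin{lemma}\label{lem:four}
There is a unique Zariski dense $\PGL_2(\Qb_p)$-local system on $M_{0,4}(\CC)$ whose three local monodromies have eigenvalue ratios $\theta^{\pm1}$. Its adjoint local system $\mathbb{A}$ descends to $\QQ(\mu_5)$, and extends over the Fermat quintic $\mathsf{F}\to\overline{M}_{0,4}$. At a cusp of $\mathsf{F}$, let $n_\sigma$ be the $\sigma$-weight of the line in $\mathbb{A}$ on which the positive local monodromy acts by $\theta$. Then:
\begin{enumerate}[(a)]
\item $n_\sigma$ is independent of the cusp, and depends only on $\sigma|_{\QQ(\mu_5)}$;
\item $n_\sigma=0$ for one conjugate pair of embeddings of $\QQ(\mu_5)$, and $n_\sigma=\pm1$ for the other pair.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the three local monodromies to elements of order $5$ in $\SL_2$. Their traces are determined by $\theta$, and their product is $\pm1$. An irreducible triple is determined up to conjugacy by these data. One of the two signs is realized in the binary icosahedral group. This proves uniqueness.

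Consider the curves $y^5=x(x-1)(x-t)$. Their first cohomology is a sum of four Galois-conjugate eigenspaces for $\mu_5$, each of rank two. For two of them the projective monodromy is the hyperbolic triangle group of type $(5,5,5)$, with its standard generators \cite{DM}. Hence one of the four has the required projective monodromy. This gives $\mathbb{A}$, as a de Rham local system over $\QQ(\mu_5)$. It extends over $\mathsf{F}$, which is ramified to order five at each cusp.

The cusps of $\mathsf{F}$ and the eigenlines are defined over $\QQ(\mu_5)$. The group $\mu_5^2\rtimes S_3$ acts on $\mathsf{F}$, transitively on the cusps. It preserves $\mathbb{A}$ geometrically, by uniqueness. It then preserves $\mathbb{A}$ over a number field, since the monodromy has trivial centralizer in $\PGL_2$. This proves (a).

The weights of $\mathbb{A}$ are $0$ and $\pm n_\sigma$. The holomorphic differentials on the curves above have the basis $dx/y^2$, $dx/y^3$, $dx/y^4$, $x\,dx/y^4$. So one conjugate pair of eigenspaces has a single Hodge type, and the other pair has two. This proves (b).
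\end{proof}

\subsection{The weights in genus $g$}
For a labeling $c$, let $2\nu(c)$ be the number of pairs of pants with all three boundary components labeled $1$. This number is even.

\begin{proposition}\label{prop:weights}
For all labelings $c$ and $d$ of $P$, the $\sigma$-weight of $\chi_c/\chi_d$ is $n_\sigma(\nu(c)-\nu(d))$.
\end{proposition}

\begin{proof}
Work at the place given by $\sigma$, and twist $\LL$ so that it is de Rham there. Let $\Theta_P$ be the operator acting on $H_c$ by the $\sigma$-weight of $\chi_c$, and let $\nu_P$ act on $H_c$ by $\nu(c)$. We must show that
\[
A_P:=\Theta_P-n_\sigma\nu_P
\]
is a scalar. By equivariance, $A_{\gamma P}=\overline{\rho}(\gamma)A_P\overline{\rho}(\gamma)^{-1}$ for every mapping class $\gamma$. By (F3), it is thus enough to show that $A_P$ is independent of $P$. The pants graph is connected \cite{HT}, so we compare $P$ with a decomposition $P'$ obtained by one elementary move. Let $Q=P\cap P'$, and let $S$ be as in (F2).

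\smallskip
\noindent\textit{Step 1.} We show that $A_P$ and $A_{P'}$ have the same trace on each $H_b$. The closed stratum of augmented Teichm\"uller space indexed by $Q$ maps onto an irreducible curve $C\subset X$ through $x_P$ and $x_{P'}$. The lifts of the twists along $Q$ fix $C$ pointwise. Their joint eigenspaces split $\LL|_C$ into local systems $\LL_b$ with fibers $H_b$. By (W2), applied on the normalization of $C$, the operators $\Theta_P$ and $\Theta_{P'}$ have the same eigenvalues on $H_b$.

The same holds for $\nu_P$ and $\nu_{P'}$, because the contribution of $S$ to $\nu$ does not depend on the curve chosen in $S$. For a torus with label $0$ or $1$, it is $0$ or $\frac12$, respectively. For a sphere with at most two labels $1$, it is $0$, and with three it is $\frac12$. With four, it is the label of the curve in $S$.

\smallskip
\noindent\textit{Step 2.} It remains to show that $A_P$ and $A_{P'}$ are scalar on $H_b$ when $\dim H_b=2$.

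In case (i), the local system $\End\LL_b$ becomes geometrically constant on a finite cover of the normalization of $C$. Parallel transport from $x_P$ to $x_{P'}$ therefore commutes with an open subgroup of the Galois group. This subgroup fixes the projectors onto the lines given by $P$ and by $P'$. These generate $\End H_b$, since the two twists act irreducibly. So $\Theta_P$ and $\Theta_{P'}$ are scalar on $H_b$, as are $\nu_P$ and $\nu_{P'}$.

In case (ii), a smooth finite cover $C'$ of $C$ maps onto $\mathsf{F}$ through the modulus of $S$. For suitable $C'$, (F1), (F2), and Lemma \ref{lem:four} identify the adjoint of $\LL_b$ with the pullback of $\mathbb{A}$ geometrically. The monodromy has trivial centralizer in $\PGL_2$, so the identification holds over a number field. At $x_P$, the $\theta$-eigenline of the local monodromy is $\Hom(H_{c_0},H_{c_1})$, where $c_i$ extends $b$ by the label $i$. Its weight is $n_\sigma$, while $\nu(c_1)-\nu(c_0)=1$. Thus $A_P$ is scalar on $H_b$, and likewise $A_{P'}$.
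\end{proof}

\subsection{Complex Hodge numbers}\label{sec:complex}
Let $h_j$ be the number of labelings of $P_0$ with $\nu=j$. For each embedding of its coefficients into $\CC$, the rigid representation $\rho$ underlies a polarized complex variation of Hodge structure on $Y$ \cite{Simpson}. For a suitable embedding, the Hodge numbers are the $h_j$, up to a shift and a reversal of indices. This is computed in \cite{GoH}. It also follows from the proof above, with the Hodge grading in place of $\Theta_P$: a variation with finite monodromy is locally constant, and a variation on an irreducible local system is unique up to shift. We write $\mathcal{H}$ for the resulting $G$-equivariant variation on $X_\CC$.

\section{Estimates in the flag variety}\label{sec:flags}

Set $n=g-1$, so that $\dim X=3n$, and let $h=\max_j h_j$.

\subsection{The distribution of the weights}

\begin{lemma}\label{lem:poly}
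One has
\[
\sum_j h_j\,t^j=(t+4)^{\lceil n/2\rceil}\prod_{i=1}^{\lfloor n/2\rfloor}\left(t+4\sin^2\frac{(2i-1)\pi}{2n}\right).
\]
\end{lemma}

\begin{proof}
Put $t=u^2$. The left side is the genus $g$ partition function of the Frobenius algebra with orthonormal basis $1,x$ and relation $x^2=1+ux$. It therefore equals $d_+^n+d_-^n$, where $d_\pm$ are the eigenvalues of multiplication by $1+x^2$. One computes $d_++d_-=d_+d_-=t+4$. Writing $t+4=4\cos^2\phi$ gives $d_+^n+d_-^n=2(2\cos\phi)^n\cos n\phi$. This is a monic polynomial in $t$ with the stated roots.
\end{proof}

For a uniformly random labeling, $\nu$ is thus distributed as a sum of $n$ independent Bernoulli variables. At least $n/2$ of them have parameter $1/5$. Let $s^2$ be the variance of $\nu$. There is an absolute constant $C_0$ such that
\begin{equation}\label{eq:stats}
N\geq 5^{n/2},\qquad s\geq\frac{\sqrt{n}}{4},\qquad h\leq\frac{C_0N}{\sqrt{n}}.
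\end{equation}
The last bound holds because the law of $\nu$ is a convolution with a binomial law. By the central limit theorem, the distribution function of $\nu$, centered and divided by $s$, tends to the standard Gaussian distribution function $\Psi$ as $g\to\infty$.

\subsection{Counting inversions}
Fix a sign $\epsilon=\pm1$. Let $x_1\leq\dots\leq x_N$ be the numbers $\epsilon\nu(c)$, shifted to have sum zero. Note that $|x_a|\leq n$. For $A\subset\{1,\dots,N\}$, set
\[
\inv(A):=\#\{(a,b)\,:\,a\in A,\ b\notin A,\ x_a>x_b\}.
\]

\begin{lemma}\label{lem:inv}
Let $g$ be sufficiently large. If $w=|A|$ satisfies $0<w<N$ and $\sum_{a\in A}x_a\geq0$, then
\[
\inv(A)>h\min(w,N-w)+3n.
\]
\end{lemma}

\begin{proof}
Changing $\epsilon$ and passing to the complement of $A$ preserves both $\inv(A)$ and the sum. So we may assume $w\leq N/2$. Suppose there are counterexamples with $g\to\infty$, and pass to a subsequence along which $w/N\to\alpha$. By \eqref{eq:stats}, with $C=C_0+1$, they eventually satisfy
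\begin{equation}\label{eq:few}
\inv(A)\leq \frac{CwN}{\sqrt{n}}.
\end{equation}

\noindent\textit{Case 1: $\alpha=0$.} Fix a real number $t$. Each $a\in A$ with $x_a>ts$ contributes at least $(\Psi(t)-o(1))N$ to $\inv(A)$. By \eqref{eq:few}, there are at most $(C/\Psi(t)+o(1))\,w/\sqrt{n}$ such elements. Taking $t=0$, we see that the positive $x_a$ with $a\in A$ sum to at most $3Cw\sqrt{n}$. Taking $t=-13C$, we see that all but $o(w)$ elements of $A$ have $x_a\leq-13Cs$. Hence
\[
\sum_{a\in A}x_a\leq\left(3-\tfrac{13}{4}+o(1)\right)Cw\sqrt{n}<0.
\]

\noindent\textit{Case 2: $\alpha>0$.} Let $A_0=\{1,\dots,w\}$ and $d=|A\setminus A_0|$. Each of the $d^2$ pairs in $(A\setminus A_0)\times(A_0\setminus A)$ has $x_a\geq x_w\geq x_b$, and at most $h^2$ of them have $x_a=x_b$. Thus $d^2\leq\inv(A)+h^2=o(N^2)$. By the Cauchy--Schwarz inequality, the sums of the $x_a$ over $A$ and over $A_0$ differ by at most $s\sqrt{2dN}=o(sN)$. The $x_a/s$ have second moment $1$, so they are uniformly integrable, and
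\[
\frac{1}{sN}\sum_{a\in A_0}x_a\longrightarrow\int_0^\alpha\Psi^{-1}(u)\,du<0.
\]

Both cases contradict the hypothesis on $A$.
\end{proof}

\subsection{Subvarieties of large codimension}
Let $D$ be a vector space of dimension $N$. Let $\Ff$ be the variety of descending filtrations of $D$ with $\dim\gr^{\epsilon j}=h_j$. A filtration of $D$ induces one on each subspace $W$. The \emph{mean weight} of $W$ is the average of its jumps.

\begin{proposition}\label{prop:codim}
There is $g_0$ such that the following holds for $g\geq g_0$. Let $\Phi\in\mathrm{GL}(D)$ have all eigenvalues of algebraic multiplicity at most $h$. Then each of these subsets of $\Ff$ has codimension greater than $3n$:
\begin{enumerate}[(a)]
\item an orbit of the centralizer of $\Phi$;
\item the set of filtrations for which some $\Phi$-stable subspace $0\neq W\neq D$ has mean weight at least that of $D$;
\item the set of filtrations compatible with a given nontrivial splitting $D=W\oplus W'$;
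\item a subvariety of dimension at most $N(N+1)/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
One has $\dim\Ff=\frac12(N^2-\sum_j h_j^2)\geq\frac12N(N-h)$. The centralizer of $\Phi$ has dimension at most $hN$. So (a) and (d) follow from \eqref{eq:stats}.

For the other two sets, let $w=\dim W$, and fix the dimensions $w_j=\dim\gr^{\epsilon j}W$. In (c) we may assume $w\leq N/2$. The codimension is then
\[
\sum_{i\neq j}w_i(h_j-w_j)\geq w(N-w-h)\geq N/2-h.
\]

In (b), the filtrations which induce the dimensions $w_j$ on a fixed $W$ form a subset of codimension $\sum_{\epsilon i>\epsilon j}w_i(h_j-w_j)$. This number is $\inv(A)$, for a set $A$ of indices representing the jumps of $W$. The condition on the mean weight says that $\sum_{a\in A}x_a\geq0$. On the other hand, the variety of $\Phi$-stable subspaces has tangent space contained in $\Hom_\Phi(W,D/W)$, of dimension at most $h\min(w,N-w)$. Lemma \ref{lem:inv} gives the result.
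\end{proof}

From now on, $g\geq g_0$.

\section{Eigenvalues of the crystalline Frobenius}\label{sec:frob}

Fix a prime $\ell$. Let $K\supset K_0$ be a number field, Galois over $\QQ$, over which every $r\in\Rr_\ell$ has an extension $\LL^r$ as in Lemma \ref{lem:descent}. Call $r$ \emph{spread} if, for some $\tau\colon K\to\Qb_\ell$, every $\tau$-weight of $\LL^r$ has multiplicity at most $h$.

\subsection{Companions are spread}
We use the notation of \S\ref{sec:cris}, and identify $\Qb_p$ with $\Qb_\ell$ as in (C3).

\begin{proposition}\label{prop:companion}
For almost all primes $p$ which split completely in $K$, the following holds. Let $\sigma\colon\Qb\to\Qb_p$ satisfy $n_\sigma\neq0$, and let $v$ be the corresponding place of $K$. Then there is a spread $r\in\Rr_\ell$ such that, for every $y\in Y(K)$, the eigenvalues of $\Phi_y$ agree up to a common factor with those of $\Fr_v^f$ on $\LL^r_y$.
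\end{proposition}

\begin{proof}
We proceed in three steps.

\smallskip
\noindent\textit{Step 1.} We construct $r$. Let $\mathbb{M}$ be the companion of $\Ee_\sigma$. By (C2) and (C3), the groups $H^0$ and $H^1$ of $\End\mathbb{M}$ on $Y_{\overline{k}}$ have dimensions $1$ and $0$. Since the model of $Y$ is proper, $\mathbb{M}$ extends to it. By smooth and proper base change, its restriction to the geometric generic fiber is an element $r\in\Rr_\ell$. On $Y_L$, the local systems $\mathbb{M}$ and $\LL^r$ differ by a character of $G_L$. This gives the statement on eigenvalues. It remains to show that $r$ is spread.

\smallskip
\noindent\textit{Step 2.} We show that $\LL^r_{y_0}$ is a sum of characters. Let $I=I_{P_0}$ and $B=Z/I$, and map $B$ to $Y$ by $z\mapsto(x_{P_0},z)$. Then $\pi_1(B_K)=I\times G_K$, and the second factor is the section given by $y_0$. By \S\ref{sec:weights},
\[
\LL^{\mathrm{cr}}|_{B_L}\cong\bigoplus_c\psi_c\otimes\chi_c,
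\]
where now the $\chi_c$ are crystalline characters of $G_L$. Let $\alpha_c$ be the eigenvalue of $\Phi_{y_0}$ belonging to $\chi_c$. At a closed point $b\in B_k$ of degree $m$, the $F$-isocrystal $\Ee_\sigma$ has eigenvalues $\psi_c(\Fr_b)\alpha_c^m$.

By Chebotarev's theorem, these eigenvalues determine the semisimplification of $\mathbb{M}|_{B_k}$. In particular $r|_I\cong\bigoplus_c\psi_c$. The $\psi_c$ are distinct, and $G_K$ commutes with $I$. Hence $\LL^r_{y_0}=\bigoplus_c\chi'_c$, for characters $\chi'_c$ of $G_K$ satisfying
\begin{equation}\label{eq:ratio}
(\chi'_c/\chi'_d)(\Fr_v)^f=\alpha_c/\alpha_d.
\end{equation}

\noindent\textit{Step 3.} We compare $p$-adic valuations in \eqref{eq:ratio}, normalized so that $p$ has valuation $1$. The valuation of $\alpha_c/\alpha_d$ is the sum of the weights of $\chi_c/\chi_d$ over the $f$ embeddings of $L$. All of these induce the same embedding of $K$, since $\sigma(K)\subset\QQ_p$. By Proposition \ref{prop:weights} and Lemma \ref{lem:four}(a), the valuation is $fn_\sigma(\nu(c)-\nu(d))$.

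By (W1), the character $\chi'_c/\chi'_d$ is de Rham above $\ell$. Let $m_\tau$ be its weights, and let $a$ be the generator of $v^k$ given by (W4). Since $p$ splits completely, there is exactly one $\tau$ for which $\tau(a)$ is not a $p$-adic unit. This is the embedding $\tau_0$ corresponding to $\sigma|_K$, and $\tau_0(a)$ has valuation $k$. So the left side of \eqref{eq:ratio} has valuation $fm_{\tau_0}$.

We conclude that $m_{\tau_0}=n_\sigma(\nu(c)-\nu(d))$. As $n_\sigma\neq0$, the $\tau_0$-weights of $\LL^r$ have multiplicities $h_j$.
\end{proof}

\subsection{The choice of $p$}

\begin{proposition}\label{prop:prime}
There are infinitely many primes $p$, split completely in $K$, with the following property. For every $\sigma$ with $n_\sigma\neq0$ and every $y\in Y(K)$, each positive power of $\Phi_y$ has all eigenvalues of multiplicity at most $h$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:descent}, the $\LL^r_y$, with $r$ spread and $y\in Y(K)$, have finitely many semisimplifications. Choose one $\LL^r_y$ for each. Let $R_1,\dots,R_m$ be these representations, together with their conjugates under coset representatives for $G_\QQ/G_K$. The eigenvalues of all the $R_i(\gamma)$ lie in one finite extension of $\QQ_\ell$. Let $e$ be the number of roots of unity in that field.

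Let $U$ be the set of $\gamma\in G_K$ such that, for all $i$, every eigenvalue of $R_i(\gamma)^e$ has multiplicity at most $h$. It is open in $G_\QQ$ and stable under conjugation.

To see that $U$ is nonempty, let $M$ be the identity component of the Zariski closure of the image of $G_K$ in $\PGL_N^m$. The condition for each $i$ defines a Zariski open subset of $M$. This subset is nonempty, by (W2), (W3), and the definition of spread. Since $M$ is irreducible, these subsets have a nonempty intersection, which meets the image of $G_K$.

By Chebotarev's theorem, infinitely many $p$ have their Frobenius class in $U$. For $\gamma\in U$, every positive power of $R_i(\gamma)$ has multiplicities at most $h$, by the choice of $e$. Now apply Proposition \ref{prop:companion}.
\end{proof}

\section{The exceptional locus}\label{sec:exceptional}

\subsection{Small curves}

\begin{proposition}\label{prop:small}
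The union of the small curves is not Zariski dense in $X_\CC$.
\end{proposition}

\begin{proof}
We use the variation $\mathcal{H}$ of \S\ref{sec:complex}, and the notation of \S\ref{sec:AS}.

\smallskip
\noindent\textit{Step 1.} We find finitely many closed subsets $\Zz_i\subset\Ff$ of codimension greater than $3n$, such that the period map sends each small curve into a translate of some $\Zz_i$. Pass to a finite \'etale cover of the normalization of the curve on which the algebraic monodromy group $M\subsetneq\SL_N$ is connected. It is reductive, by the semisimplicity theorem \cite{Deligne}.

If $M$ is reducible, the variation on the curve is a direct sum of two nonzero variations \cite{Deligne}. Then Proposition \ref{prop:codim}(c) applies.

If $M$ is irreducible, it is semisimple. There are finitely many such subgroups up to conjugacy, and $\dim M\leq N(N+1)/2$ by Dynkin's classification. By the theorem of the fixed part, the Hodge cocharacter at each point preserves the spaces of $M$-invariant tensors. So it normalizes $M$, and thus lies in $M\cdot\mathbb{G}_m$. These cocharacters vary continuously, and are therefore conjugate under $M$. The period map then lands in a single flag variety of $M$, of dimension at most $\frac12\dim M$. Finitely many of these occur for each $M$, and Proposition \ref{prop:codim}(d) applies.

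\smallskip
\noindent\textit{Step 2.} We show that the union of the small curves is constructible. Let $V_i$ be the set of $q\in\varpi^{-1}(\Zz_i)$ at which the leaf through $q$ meets $\varpi^{-1}(\Zz_i)$ in positive dimension. This condition says that, for all $k$, the local ring of the intersection has length at least $k$ modulo the $k$-th power of its maximal ideal. The foliation is algebraic, so each of these conditions is Zariski closed, and so is $V_i$.

By Step 1, every small curve lies in the union of the projections of the $V_i$. By Theorem \ref{thm:AS}, every point of these projections lies on a small subvariety of positive dimension, hence on a small curve.

\smallskip
\noindent\textit{Step 3.} Suppose the union is dense. It then contains a nonempty open set. The normalized curves in $X_\CC$ form countably many smooth families, and smallness is constant in each. Hence there is a smooth projective family $\mathcal{C}\to T$ of small curves, with $T$ smooth and connected, which dominates $X_\CC$.

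The monodromy on $\mathcal{C}$ is Zariski dense in $\PGL_N$, and it normalizes the monodromy of a fiber. Since $\PGL_N$ is simple, the projective monodromy of a fiber is trivial. The period map is thus constant on the fibers.

Consider the Griffiths line bundle $\Lambda=\bigotimes_j\det F^j(\End\mathcal{H})$. It is nef, and it has degree zero on a curve exactly when the period map is constant on that curve. It is not numerically trivial, because $\mathcal{H}$ is irreducible and has more than one Hodge type. A power of $\Lambda$ descends to $X/G=\overline{M}_g$. By Gibney, Keel, and Morrison \cite{GKM}, a nonzero nef divisor on $\overline{M}_g$ is big. So $\Lambda$ has positive degree on the fibers of a dominating family of curves, a contradiction.
\end{proof}

Let $\Sigma\subset\overline{M}_g$ be the image of the Zariski closure of the union of the small curves defined over $\Qb$. By Proposition \ref{prop:small}, it is a proper closed subset.

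\subsection{The $p$-adic period map}
Let $p$ and $\sigma$ be as in \S\ref{sec:cris}, with $\sigma(K_0)\subset\QQ_p$. The points of $X(\QQ_p)$ with a given reduction lie in a closed polydisc $\Delta$ inside their residue disc. Choose one of them, and let $(D,\Phi)$ be the fiber of $\Ee_\sigma$ there. By (C1), transporting the filtration to $D$ defines an analytic map $\varpi_\sigma$ from $\Delta$ to a flag variety $\Ff$ of $D$.

\begin{lemma}\label{lem:padic}
Let $X'\subset X_{\Qb}$ be an irreducible closed subvariety which is not small. Let $\Zz\subset\Ff$ be closed of codimension greater than $3n$. Then $X'\cap\varpi_\sigma^{-1}(\Zz)$ is not Zariski dense in $X'$.
\end{lemma}

\begin{proof}
Identify $\Qb_p$ with $\CC$. We first show that $X'$ is not $\Ee_\sigma$-small. The irreducible flat bundle $\Ee_\sigma$ pulls back to a semisimple flat bundle on a resolution of $X'$ \cite{Simpson}. Its algebraic monodromy group $M\subset\PGL_N$ is thus reductive. By (C2), the groups $M$ and $\PGL_N$ have the same invariants in every tensor power of $\End\CC^N$. The affine variety $\PGL_N/M$ therefore has only constant functions, and $M=\PGL_N$. In particular, Theorem \ref{thm:AS} applies to $\Ee_\sigma$ on $X$.

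We now argue as in \cite[\S 9]{LV}. The analytic set $\varpi_\sigma^{-1}(\Zz)$ has finitely many irreducible components. Let $U$ be one of them, and let $x\in U$. In the completed local ring of $X$ at $x$, the $p$-adic and the complex horizontal sections are the same power series. So the formal germ of $\varpi_\sigma^{-1}(\Zz)$ at $x$ is that of the intersection of $\varpi^{-1}(\Zz)$ with a complex leaf.

By Theorem \ref{thm:AS}, this germ lies, up to nilpotents, in a finite union of $\Ee_\sigma$-small subvarieties. The same union contains a neighborhood of $x$ in $U$, and hence all of $U$. Thus $\varpi_\sigma^{-1}(\Zz)$ lies in finitely many $\Ee_\sigma$-small subvarieties. None of them contains $X'$.
\end{proof}

\section{Proof of the finiteness theorem}\label{sec:proof}

\subsection{Rational points}
Let $g_0$ be as in Proposition \ref{prop:codim}, and let $\Sigma$ be as in \S\ref{sec:exceptional}.

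\begin{theorem}[Finiteness theorem]\label{thm:main}
Let $g\geq g_0$. Let $T$ be a projective variety over a number field $K$, with a finite morphism $T\to\Mfive_K$. Then all but finitely many points of $T(K)$ map to $\Sigma$.
\end{theorem}

\begin{proof}
We may enlarge $K$ freely. The fiber product of $T$ and $X$ over $\Mfive$ is finite \'etale over $T$ and finite over $X$. By the theorems of Chevalley--Weil and Hermite, all points of $T(K)$ lift to it over one finite extension of $K$. So we may assume that $T=X$, and that $K$ is as in \S\ref{sec:frob}.

Suppose the statement fails. There is then an irreducible subvariety $X'\subset X$ of positive dimension, not mapping into $\Sigma$, in which the $K$-points are Zariski dense. It is not small, since otherwise it would be a union of small curves.

\smallskip
\noindent\textit{Step 1.} Choose $p$ as in Proposition \ref{prop:prime}. By Lemma \ref{lem:descent}, extend $\rho_p$ to a local system $\LL$ over a finite extension $K'$ of $K$. By the same lemma, there is a Zariski dense subset $\Omega\subset X'(K)$ such that:
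\begin{enumerate}[(i)]
\item the representations $\LL_y$ of $G_{K'}$, for $y\in\Omega$, have the same semisimplification;
\item the points of $\Omega$ have the same reduction at each place of $K$ above $p$.
\end{enumerate}

Fix $\sigma_0$ with $n_{\sigma_0}\neq0$, and let $\sigma\in\{\sigma_0,\overline{\sigma}_0\}$. Then $n_\sigma=\pm1$, by Lemma \ref{lem:four}(b). Over a finite extension of $L$, the local systems $\LL$ and $\LL^{\mathrm{cr}}$ differ by a Galois character. Passing to this extension replaces the $\Phi_y$ by a common power.

By (ii), the set $\Omega$ lies in one polydisc $\Delta$, with period map $\varpi_\sigma\colon\Delta\to\Ff$. By Proposition \ref{prop:weights}, the variety $\Ff$ is that of Proposition \ref{prop:codim}, with $\epsilon=n_\sigma$. By the choice of $p$, the operator $\Phi$ satisfies the hypothesis of that proposition.

\smallskip
\noindent\textit{Step 2.} Suppose the $\LL_y$, for $y\in\Omega$, are irreducible. They are then isomorphic to one another, and so are the triples $(D,\Phi,\varpi_\sigma(y))$. Hence $\varpi_\sigma(\Omega)$ lies in one orbit of the centralizer of $\Phi$. Proposition \ref{prop:codim}(a) and Lemma \ref{lem:padic} contradict the density of $\Omega$.

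\smallskip
\noindent\textit{Step 3.} Suppose instead that they are reducible. Let $y\in\Omega$, and let $W\subset\LL_y$ be a subrepresentation of dimension $w$, with $0<w<N$. The character
\[
\chi=(\det W)^{N}\otimes(\det\LL_y)^{-w}
\]
does not change when $\LL$ is twisted, so it is de Rham above $p$ by (W1). Its $\tau$-weight $m_\tau$ is $Nw$ times the difference between the mean $\tau$-weights of $W$ and of $\LL_y$.

By Lemma \ref{lem:four}(b), there is $\tau$ with $n_\tau=n_{\overline{\tau}}=0$. At each of these two embeddings, all weights of $\LL_y$ coincide, by Proposition \ref{prop:weights} and (W2). Thus $m_\tau=m_{\overline{\tau}}=0$. Now (W4) gives $m_{\sigma_0}+m_{\overline{\sigma}_0}=0$, so that $m_\sigma\geq0$ for some $\sigma\in\{\sigma_0,\overline{\sigma}_0\}$.

For this $\sigma$, the subrepresentation $W$ gives a $\Phi$-stable subspace of $D$ whose mean weight, for the filtration $\varpi_\sigma(y)$, is at least that of $D$. So $\varpi_\sigma(y)$ lies in the set of Proposition \ref{prop:codim}(b). By Lemma \ref{lem:padic}, the set $\Omega$ is a union of two subsets which are not dense in $X'$. This is again a contradiction.
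\end{proof}

\subsection{Proof of the thickness corollary}
Thicknesses are multiplied by ramification indices under base change, so we may assume $K\supset K_0$. Enlarge $S$ so that it contains the places above $5$, and so that $X\to\Mfive$ extends to a finite \'etale cover over $\mathscr{O}_{K,S}$.

Let $C$ be a curve as in the statement, and let $v\notin S$. Over the strict henselization at $v$, the smoothing parameter of each node is a unit times a power of the uniformizer, with exponent divisible by $5$. It is therefore a fifth power. Hence the moduli point of $C$ extends to a point of $\Mfive$ over this ring.

It follows that the fiber of $X$ over $[C]$ is a finite \'etale $K$-scheme of fixed degree, unramified outside $S$. By Hermite's theorem, all these fibers split over one number field $K'$. Now apply Theorem \ref{thm:main} to $X$ over $K'$. \qed

\section{Examples}\label{sec:examples}

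We list some varieties to which the finiteness theorem applies, for $g\geq g_0$.

\subsection{Nilpotent level structures}
Let $\pi$ be the fundamental group of a closed surface of genus $g$. Let $\pi^{(4)}$ be the fourth term of its lower central series, and let $\pi^5$ be the subgroup generated by fifth powers. Pikaart and de Jong \cite{PJ} study the compactified moduli space of curves with a level structure for the finite group $\pi/\pi^{(4)}\pi^5$. Its components are smooth projective varieties of dimension $3g-3$, ramified over $\Mg$ to order five along every boundary branch. They are finite \'etale over $\Mfive$, so they satisfy the strong Bombieri--Lang conjecture.

\subsection{Other twisted curves}
For every $m\geq1$, the stack of twisted curves with stabilizers $\mu_{5m}$ maps to $\Mfive$. The conjecture therefore holds for each projective variety which is finite and surjective over that stack.

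\subsection{Subvarieties}
Let $X'$ be an irreducible subvariety of one of the varieties above, and suppose that $X'$ does not map into $\Sigma$. Then the preimage of $\Sigma$ is a proper closed subset of $X'$, and it contains all but finitely many points of $X'$ over each number field.

\end{document}
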